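\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\tP}{\tilde\Psi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{On scalar-curvature gluings across horns: the sharp range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We glue asymptotically Euclidean metrics, with interpolating scalar curvature, across regions which open more slowly than cones. For horns of width $x_n^\alpha$ in $\R^n$ and metrics decaying as $r^{-\tau}$, we prove that this is always possible if and only if $\alpha>3/(n+1)$ and $\alpha\ge1-\tau/2$. For scalar-flat metrics the exact range is $\alpha>\max\{3/(n+1),1-\tau\}$.
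\end{abstract}

\section{Introduction}

Carlotto and Schoen \cite{CS} discovered that a scalar-flat asymptotically Euclidean (AE) metric can be made Euclidean outside a cone. Chru\'sciel and Delay \cite{CD} extended this to a gluing of any two AE metrics across a cone-like set, with the scalar curvature interpolated as in \cite{Delay}. Both constructions lose some decay. For cones, this loss has since been removed by Aretakis, Czimek and Rodnianski \cite{ACR}, by Mao and Tao \cite{MT}, and by Le Floch and LeFloch \cite{LL}.

Less is known about the shape of the region. Carlotto \cite[Open Problem 3.14]{Car} asked whether cones can be replaced by smaller sets. The best answer known to us is that of Mao and Tao \cite{MT}, who construct non-trivial small vacuum initial data supported in the horn $\{|x'|\le x_n^\alpha\}$, where $x=(x',x_n)$, for $3/(n+1)<\alpha<1$. Their gluing theorem is for cones. This leaves three questions:
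\begin{enumerate}
\item Can two \emph{given} metrics be glued across a horn?
\item Is $3/(n+1)$ a geometric threshold, or a limitation of the method?
\item How does the answer depend on the decay rate of the metrics?
\end{enumerate}

We answer all three for the scalar-curvature problem of \cite{CD}. Let $\Omega$ be the region $\{x_n^\alpha<|x'|<2x_n^\alpha,\ x_n\ge1\}$, closed off by a smooth cap which avoids the origin. A \emph{gluing} of $g$ and $\hat g$ across $\Omega$ is a smooth metric which tends to the Euclidean metric $\delta$ at infinity, equals $\hat g$ on the inner side of $\Omega$ and $g$ on the outer side, and has scalar curvature $\chi R(\hat g)+(1-\chi)R(g)$, where $\chi$ is a fixed cut-off function.

\begin{theorem}\label{Tintro}
Let $n\ge3$, $0<\alpha<1$ and $0<\tau\le n-2$.
\begin{enumerate}
\item[(1)] Any two AE metrics of order $\tau$ can be glued across $\lambda\Omega$, for all large $\lambda$, if and only if
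\[
\alpha>\frac3{n+1}\quad\text{and}\quad\alpha\ge1-\frac\tau2 .
\]
\item[(2)] Any two scalar-flat AE metrics of order $\tau$ can be glued across $\lambda\Omega$, for all large $\lambda$, if and only if
\[
\alpha>\frac3{n+1}\quad\text{and}\quad\alpha>1-\tau .
\]
\end{enumerate}
When the conditions fail, there is a pair which cannot be glued for any $\lambda$.
\end{theorem}

In dimension three the threshold is thus $\alpha=3/4$, and it is not attained. In particular, an AE metric on $\R^3$ with $R\ge0$ which equals $\delta$ outside a paraboloid is flat.

The existence part rests on our main gluing result, Theorem~\ref{Tglue}. It allows general widths, and for cones it gives the gluing of \cite{CD} without loss of decay. The non-existence part rests on Theorem~\ref{Trigid}, which assumes nothing about derivatives of the metric. The inequalities used in both proofs are established in Section~\ref{Sineq}. In Section~\ref{Sappl} we deduce Theorem~\ref{Tintro}, and a necessary and sufficient integral condition for widths which are not powers.

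Our existence proof follows \cite{MT,MOT} (see also \cite{IMOT}) in inverting the linearised operator by support-preserving operators of Bogovski\u\i\ type. The non-existence proof starts from Witten's identity \cite{Witten}, applied to a whole frame of harmonic spinors in the spirit of \cite{BF}. Its new ingredient is the differential inequality \eqref{ode} for the energy of this frame.

\section{Definitions, notations and conventions}\label{Sdef}

Throughout, $n\ge3$ and $r=(1+|x|^2)^{1/2}$. A smooth metric $g$ on $\R^n$ is \emph{AE of order $\tau>0$} if $\partial^l(g-\delta)=O(r^{-\tau-l})$ for all $l$. The gluings across $\lambda\Omega$ only involve the asymptotic region, so they apply equally to AE ends of other manifolds.

A \emph{profile} is a smooth function $w:[1,\infty)\to(0,\infty)$ with $0\le tw'\le w$ and $w^{(l)}=O(wt^{-l})$ for all $l$. It is \emph{sub-conical} if $tw'\le\gamma w$ for some $\gamma<1$. We set
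\[
I(T)=\int_T^\infty\frac{t^2\,dt}{w(t)^{n+1}}\in(0,\infty],\qquad
m_\tau(T)=1+\int_1^Tt^{-2-\tau}w(t)^{n-1}dt .
\]

Let $\Omega\subset\R^n$ be a connected open set with smooth boundary, with $0\notin\overline\Omega$. Let $\chi:\R^n\to[0,1]$ be smooth, with $\supp d\chi\subset\Omega$ and $\chi\in\{0,1\}$ outside $\Omega$. Put $\Omega^+=\Omega\cup\supp\chi$. We use one of two systems of coordinates:
\begin{itemize}
\item \emph{cone-like case:} $t=\max(|x|,1)$, $w(t)=t$ and $y=x/|x|\in S^{n-1}$;
\item \emph{horn-like case:} $t=\max(x_n,1)$, $w$ is a profile and $y=x'/w(t)\in\R^{n-1}$.
\end{itemize}
We call $(\Omega,\chi)$ a \emph{gluing region} if $\Omega^+\cap\{t=1\}$ is bounded and if, on $\{t>1\}$, we have $\Omega=\{y\in\Sigma\}$ for a bounded connected smooth domain $\Sigma$, while $\chi$ is a compactly supported function of $y$ which equals one on a non-empty open set disjoint from $\Sigma$. As in \cite{CD} we write
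\[
g_\chi=\chi\hat g+(1-\chi)g,\qquad R_\chi=\chi R(\hat g)+(1-\chi)R(g).
\]
A gluing across $\Omega$ is then a smooth metric which tends to $\delta$ at infinity, equals $g_\chi$ outside $\Omega$, and has scalar curvature $R_\chi$. For $\lambda\Omega$ we use $\chi(\cdot/\lambda)$.

We cut $\Omega$ into cells of size $w$. Let $s(t)=\int_1^tdu/w(u)$ and define $t_j$ by $s(t_j)=j$. A subscript $j$ on a function of $t$ denotes its value at $t_j$. Set
\[
U_0=\Omega\cap\{s<2\},\qquad U_j=\Omega\cap\{j<s<j+2\}\quad(j\ge1),\qquad \Omega_J=\bigcup_{j\ge J}U_j .
\]
The $U_j$ are bounded connected Lipschitz domains, on which $t\asymp t_j$ and $w\asymp w_j$. For $j\ge1$, a shift of $s$ at fixed $y$ identifies $w_j^{-1}U_j$ with $U_1$. These identifications and their inverses have derivatives of every order bounded uniformly in $j$. We use the scaled norms
\[
\|f\|_{k,j}^2=\sum_{l\le k}w_j^{2l-n}\int_{U_j}|\partial^lf|^2dx .
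\]
Finally, fix points $x_{(j)}\in U_j$ and cut-offs $\Phi_j=\Phi(s-j)$, where $\Phi=1$ on $(-\infty,5/4]$ and $\Phi=0$ on $[7/4,\infty)$. For $f$ supported in $\overline\Omega$ set
\begin{equation}\label{bracket}
[f]_j=w_j^2\|f\|_{k,j}+w_j^{2-n}\Big|\int\Phi_jf\Big|+w_j^{1-n}\Big|\int\Phi_j\,(x-x_{(j)})f\Big| .
\end{equation}

\section{Gluing on cone-like and horn-like sets}

Let $(\Omega,\chi)$ be a gluing region and $k>n/2$ an integer. Let $m:[1,\infty)\to[1,\infty)$ be continuous and non-decreasing, with $m(2t)\le Cm(t)$. One should think of $m(T)$ as the mass enclosed below the level $t=T$. We set
\[
a=\frac{t\,m}{w^{n-1}},\qquad \|p\|=\sum_{l\le k+2}\sup_{\Omega^+}\,a^{-1}w^l|\partial^lp| .
\]

\begin{theorem}\label{Tglue}
Suppose that
\begin{equation}\label{cond}
\sup_{T\ge1}m(T)I(T)<\infty ,
\end{equation}
and let $g_0$ be AE of order $\tau$, with $\int_1^\infty t^{-\tau}w^{-1}dt<\infty$. There are $\epsilon,C>0$ with the following property. If $g,\hat g$ are smooth metrics with $\|g-g_0\|\le\epsilon$ and
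\begin{equation}\label{eta}
\eta:=\|\hat g-g\|+\sup_{T\ge1}\frac1{m(T)}\int_{\Omega^+\cap\{t\le T\}}|R(\hat g)-R(g)|\,dx\le\epsilon ,
\end{equation}
then there is a smooth symmetric tensor $h$ on $\R^n$, supported in $\overline\Omega$, such that $g_\chi+h$ is a metric and
\[
R(g_\chi+h)=R_\chi,\qquad |\partial^lh|\le C\eta\,a\,w^{-l}\quad\text{for }l<k+2-n/2 .
\]
\end{theorem}

\begin{remark}
The choice $g_0=\delta$ is always allowed. In the cone-like case every AE metric $g_0$ is allowed, and $m=t^{n-2-\sigma}$ gives $a=t^{-\sigma}$ for $0<\sigma\le n-2$. So $h$ decays as fast as $\hat g-g$. For $\sigma<n-2$ the first term in \eqref{eta} controls the second. For $\sigma=n-2$ the second term asks that $R(\hat g)-R(g)$ be small in $L^1$.
\end{remark}

\begin{remark}
For $w=t^\alpha$ and $m=1$, condition \eqref{cond} reads $\alpha>3/(n+1)$, and $a=t^{1-\alpha(n-1)}$ is the decay rate of the examples in \cite{MT}. In general $a\le C\,mI\,(w/t)^2$ by Lemma~\ref{Lm}. Hence $mI=O(t^{-\sigma})$ gives the usual AE bounds $\partial^lh=O(r^{-\sigma-l})$ for $l\le2$.
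\end{remark}

\begin{proof}[Proof of Theorem~\ref{Tglue}]
Let $X$ and $Y$ be the Banach spaces of symmetric tensors in $H^{k+2}_{\rm loc}(\R^n)$, respectively functions in $H^k_{\rm loc}(\R^n)$, which are supported in $\overline\Omega$ and have finite norm
\[
\|h\|_X=\sup_j a_j^{-1}\|h\|_{k+2,j},\qquad
\|f\|_Y=\sup_j m_j^{-1}\sum_{i\le j}w_i^n\|f\|_{k,i}.
\]
Put $b=a^2w^{-2}+t^{-1-\tau}aw^{-1}$. By Lemma~\ref{Lm} and the hypothesis on $\tau$, the function $a$ is bounded and
\begin{equation}\label{bint}
\int_1^Tb\,w^{n-1}dt=\int_1^T\big(a^2w^{n-3}+m\,t^{-\tau}w^{-1}\big)dt\le Cm(T).
\end{equation}
Consequently
\begin{equation}\label{bY}
\|f\|_Y\le C\sup_j b_j^{-1}\|f\|_{k,j}.
\end{equation}

For a symmetric tensor $p$ let $\kappa(p)^{il}=p^{il}-g_0^{il}\tr_{g_0}p$, with indices raised by $g_0$. This is an invertible algebraic map. Let $Lp=\partial_i\partial_l\kappa(p)^{il}$. The linearised scalar curvature at $g_0$ is $Pp=\nabla_i\nabla_l\kappa(p)^{il}-\mathrm{Ric}^{il}p_{il}$. Thus $P-L$ is a first-order operator, with coefficients $O(r^{-1-\tau})$ in order one and $O(r^{-2-\tau})$ in order zero.

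Proposition~\ref{Pdiv} provides an operator $Q_0$ with $LQ_0f=f$ and
\begin{equation}\label{Q0}
\|Q_0f\|_X\le C\sup_j\,[f]_j/a_j .
\end{equation}
We have $|x-x_{(j)}|\le Ct_j$ on $\Omega^+\cap\supp\Phi_j$, and $w\le Ct$. Hence $[f]_j\le Ca_j\|f\|_Y$, and $Q_0:Y\to X$ is bounded.

\emph{Step 1: a right inverse of $P$.} Write $PQ_0=\mathrm{Id}+K$, where $K=(P-L)Q_0$. Then
\[
w_j^n\|Kf\|_{k+1,j}\le Ct_j^{-\tau}m_j\|f\|_Y,\qquad \sum_jt_j^{-\tau}\le C\int_1^\infty t^{-\tau}w^{-1}dt<\infty .
\]
By Rellich's theorem $K$ is compact on $Y$. So the range of $\mathrm{Id}+K$ is closed and has finite codimension.

Let $Y_J\subset Y$ consist of the functions supported in $\overline{\Omega_J}$. Using Proposition~\ref{Pdiv} on $\Omega_J$ we get in the same way an operator $K_J$ on $Y_J$, of norm at most $C\sum_{j\ge J}t_j^{-\tau}$. Fix $J$ so that this is less than one. Since $K_J$ gains a derivative locally, $(\mathrm{Id}+K_J)^{-1}$ preserves smoothness. Therefore the space $\mathcal D=Y\cap P(X\cap C^\infty)$ contains $Y_J\cap C^\infty$.

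Suppose that $N\in Y^*$ annihilates $\mathcal D$. As a distribution on $\Omega$ it satisfies $P^*N=0$ and vanishes on $\Omega_J$. The trace of $P^*N=0$ is elliptic, so $N$ is smooth. The full equation is then a linear second-order ODE along geodesics, so $N=0$ on the connected set $\Omega$. Now $C_c^\infty(\Omega)+(Y_J\cap C^\infty)$ is dense in $Y$, as one sees by approximating cell by cell with summable errors. Hence $N=0$, and $\mathcal D$ is dense in $Y$.

It follows that the range of $\mathrm{Id}+K$ has a finite-dimensional complement inside $\mathcal D$. We obtain a bounded $Q:Y\to X$ with $PQ=\mathrm{Id}$, such that each $Qf$ is the sum of a smooth tensor and of $Q_0u$ for some $u\in Y$.

\emph{Step 2: the linear error.} Let $p=\hat g-g$. Since $H^k$ is an algebra, Taylor's formula on the rescaled cells gives
\begin{equation}\label{taylor}
\|R(g+p')-R(g)-Lp'\|_{k,j}\le C\eta\,b_j\qquad\text{whenever }\|p'\|_{k+2,j}\le C\eta\,a_j .
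\end{equation}
In the same way $|R(\hat g)-R(g)-Lp|\le C\eta b$ pointwise on $\Omega^+$. By \eqref{eta} and \eqref{bint}, $\int\chi\Phi_j|Lp|\le C\eta m_j$.

The function $f_0=\chi Lp-L(\chi p)$ is smooth and supported in $\Omega$, and $w_j^2\|f_0\|_{k,j}\le C\eta a_j$. It need not belong to $Y$, but its moments are small. Indeed, for an affine function $\ell$,
\[
\int\Phi_j\ell f_0=\int\chi\Phi_j\ell\,Lp-\int\chi\,\kappa(p)^{il}\partial_i\partial_l(\Phi_j\ell),
\]
and the last integrand is supported in $\supp\chi\cap\supp d\Phi_j$, within distance $Cw_j$ of $x_{(j)}$. For $\ell=1$ the right-hand side is at most $C\eta(m_j+a_jw_j^{n-2})$ in absolute value. For the components of $x-x_{(j)}$ it is at most $C\eta(t_jm_j+a_jw_j^{n-1})$. Hence $[f_0]_j\le C\eta a_j$. By \eqref{Q0}, the smooth tensor $h_0=Q_0f_0$ satisfies $\|h_0\|_X\le C\eta$.

\emph{Step 3: the fixed point.} We look for $h=h_0+Qf$ with $f\in Y$. The equation becomes $f=-\mathcal N(f)$, where
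\[
\mathcal N(f)=R(g_\chi+h_0+Qf)-R_\chi-PQf
\]
is supported in $\overline\Omega$. We have
\[
\mathcal N(0)=\big(R(g+\chi p+h_0)-R(g)\big)-\chi\big(R(g+p)-R(g)\big)
\]
and $L(\chi p+h_0)=\chi Lp$. So \eqref{taylor} and \eqref{bY} give $\|\mathcal N(0)\|_Y\le C\eta$. On $U_j$ the metric $g_\chi+h_0+Qf$ differs from $g_0$ by at most $C(\epsilon+\|f\|_Y)a_j$ in the norm $\|\cdot\|_{k+2,j}$. Therefore
\[
\|\mathcal N(f)-\mathcal N(f')\|_{k,j}\le C(\epsilon+\|f\|_Y+\|f'\|_Y)\,\|f-f'\|_Y\,a_j^2w_j^{-2}
\]
for small $f,f'$. By \eqref{bY}, for small $\epsilon$ the map $-\mathcal N$ is a contraction of a ball of radius $C\eta$ in $Y$. Its fixed point gives a solution with $\|h\|_X\le C\eta$. The pointwise bounds follow from the Sobolev embedding.

\emph{Step 4: smoothness.} Write $h$ as $Q_0u$ plus a smooth tensor, and suppose that $u\in H^l_{\rm loc}(\R^n)$ for some $l\ge k$. As $LQ_0u=u$, the equation has the form
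\[
u+c\cdot\partial^2Q_0u\in H^{l+1}_{\rm loc},\qquad c\in H^{l+2}_{\rm loc},\quad |c|\le C\epsilon .
\]
Here $c$ is the difference of the leading coefficients of $R$ at $g_\chi+h$ and at $g_0$, cut off away from $\overline\Omega$. Let $\psi\in C_c^\infty(\R^n)$. By the last assertion of Proposition~\ref{Pdiv}, we have $\psi u+c\cdot A(\psi u)\in H^{l+1}$ for a compactly supported pseudodifferential operator $A$ of order zero whose $L^2$ norm is bounded independently of $\psi$ and $l$.

Apply a difference quotient of $\partial^l$. Its commutators with $c$ and $A$ are uniformly bounded from $H^l$ to $L^2$. Moreover $\mathrm{Id}+c\cdot A$ is invertible on $L^2$ once $\epsilon$ is small, independently of $l$. Thus $\psi u\in H^{l+1}$, and $h$ is smooth by induction.
\end{proof}

\section{Beyond the threshold}\label{Srigid}

In this section $t=x_n$, and $w$ is a sub-conical profile. A \emph{sub-horn} is a set $\{t>t_*,\ x'/w(t)\in\Sigma'\}$ with $\Sigma'$ open and non-empty.

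\begin{theorem}\label{Trigid}
Let $(M,g)$ be a smooth connected spin manifold without boundary, with $R(g)\ge0$. Suppose that $M$ is the union of a compact set and of an end identified with the complement of a ball in $\R^n$. On the end, suppose that $C^{-1}\delta\le g\le C\delta$, and that $g=\delta$ outside the union of a bounded set and of $\{t>1,\ |x'|<Cw(t)\}$.
\begin{enumerate}
\item[(a)] If $I(1)=\infty$, then $(M,g)$ is the Euclidean space.
\item[(b)] If $R(g)\ge c\,t^{-2-\tau}$ on a sub-horn, with $c,\tau>0$, then $\sup m_\tau I<\infty$.
\item[(c)] If $w=t^\alpha$ with $\alpha>3/(n+1)$, and $g\to\delta$ at infinity, then there is no sub-horn on which $g_{nn}\le1-c\,t^{\alpha-1}$ with $c>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
No ADM mass need exist under these hypotheses. Part (a) applies to maximal vacuum initial data, for which $R\ge0$. We do not treat general second fundamental forms, non-spin manifolds, or metrics which are not uniformly equivalent to $\delta$.
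\end{remark}

\begin{remark}
The following heuristic, which is not used below, explains the threshold. A mass $\mu$ forces the cross-section of the horn at height $t$ to have an area deficit of order $\mu t$. On a disc of radius $w$ such a deficit costs energy $(\mu t)^2/w^{n+1}$ per unit length, and this energy adds to the mass. So $\mu'\gtrsim\mu^2t^2w^{-n-1}$, and $\mu$ blows up unless $I<\infty$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{Trigid}]
Translating along the axis and multiplying $w$ by a constant, we may assume that $M$ coincides with $(\R^n,\delta)$ outside $H_1=\{t>1,\ |x'|<w\}$. Extend $w$ to a smooth positive function on $[0,\infty)$ and let $H=\{t>0,\ |x'|<2w\}$. An integral over $H$ with respect to $dV$ refers to the corresponding part of $(M,g)$, and one with respect to $dx$ to the Euclidean horn.

We write $\|\cdot\|_t$ for the $L^2$ norm on the disc $\{|x'|<4w(t)\}$ at height $t$. We shall repeatedly use the Poincar\'e inequality
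\[
\|u\|_{L^2(U)}\le C\|u\|_{L^2(U')}+Cw\|\nabla u\|_{L^2(U)},
\]
where $U\subset\R^{n-1}$ is a disc or an annulus of size $w$, and $U'\subset U$ has comparable measure. Annuli are connected because $n\ge3$. By Kato's inequality it applies, for large $t$, to tensors and spinors on $(M,g)$ with the covariant derivative.

\emph{Step 1: notation.} Let $\mathbb S$ be the spinor bundle and $\mathbb S_0$ the spinor module of $\R^n$, with $e_i^2=-1$. We work with sections $\Psi$ of $\mathrm{Hom}(\mathbb S_0,\mathbb S)$ and the product $\langle\Psi,\Psi'\rangle=\mathrm{Re}\tr(\Psi^*\Psi')/\dim\mathbb S_0$. Outside $H_1$ we identify $\mathbb S$ with $\mathbb S_0$, and $\one$ denotes the identity. Define
\[
q=|\nabla\Psi|^2+\tfrac14R|\Psi|^2,\qquad
W_\Psi(v)=\langle\nabla_v\Psi+v\cdot D\Psi,\Psi\rangle,\qquad
\theta^i(v)=\langle v\cdot\Psi,\Psi e_i\rangle ,
\]
where $D$ is the Dirac operator. For $\Psi=\one$ we have $\theta^i=dx^i$. The Lichnerowicz formula and a direct computation give
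\begin{equation}\label{divs}
\dv W_\Psi=q-|D\Psi|^2,\qquad \dv\theta^i=2\langle D\Psi,\Psi e_i\rangle .
\end{equation}

Fix a cut-off $\varphi$ equal to one near $\overline{H_1}$ and supported in $H$, with $|d\varphi|\le C/w$. For $\zeta$ defined outside $H_1$, let $\bar\zeta(t)$ be its mean over the annulus $\{w<|x'|<2w\}$ at height $t$, and put
\[
\tz=(1-\varphi)\zeta+\varphi\bar\zeta .
\]
This is defined on all of $\R^n$ and equals $\zeta$ outside $H$. As $w'$ is bounded, $|\bar\zeta'|$ is bounded by a multiple of the mean of $|\nabla\zeta|$ over the annulus. So, on each slice of $H$, the Poincar\'e inequality bounds the $L^2$ norm of $\nabla\tz$ by that of $\nabla\zeta$ outside $H_1$.

Fix $\beta$ with $\max\{0,\gamma(n-1)-1\}<\beta<n-2$. For large $S$ let
\[
\rho=\rho_S=\big(1+(\hat r/S-1)_+^4\big)^{-\beta/4},\qquad\hat r=\max(|x'|,|t|),
\]
extended by one to the compact part of $M$. On $\{t>0,\ |x'|<4w\}$ it depends on $t$ only, and
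\begin{equation}\label{rho}
|d\rho|\le C\rho/r,\qquad|\rho''|\le C\rho/t^2,\qquad|\rho''|^2\le C\rho\,|t\rho'|\,t^{-4},\qquad S\partial_S\rho=|t\rho'| .
\end{equation}
The first inequality, and $\partial_S\rho\ge0$, hold everywhere. Below, constants are independent of $S$, and $o(1)$ refers to $S\to\infty$. If $D\zeta=0$ outside $H$, and $\tz/r$ and $\nabla\tz$ lie in $L^2(\rho\,dx)$, then Proposition~\ref{Phardy} gives
\begin{equation}\label{hardy}
\int\rho\,r^{-2}|\tz|^2\le C\int\rho|\nabla\tz|^2,\qquad
\int_{\hat r\ge S}\rho\,r^{-2}|\tz|^2\le o(1)\int\rho|\nabla\tz|^2 .
\end{equation}

\emph{Step 2: a bounded harmonic frame.} Complete the compactly supported sections in the norm $(\int q)^{1/2}=\|D\Psi\|_{L^2}$. By Hardy's inequality, the elements of the completion satisfy $\Psi/r\in L^2$. The operator $D$ maps this space onto $L^2$, because an $L^2$ harmonic spinor on a complete manifold with $R\ge0$ is parallel, hence zero here.

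Let $\phi=\phi_1(x/N)$ with $N$ large, where $\phi_1\in C_c^\infty(\R^n)$ equals one near $0$. Solve $D\Psi=(1-\varphi)D(\phi\one)$, and set $\zeta=\Psi-\phi\one$ and $\tP=\phi\one+\tz$. Outside $H$ we have $\tP=\Psi$ and $D\zeta=0$. Quantities built from $\tP$ or $\tz$ always refer to $\delta$. Write $\mathcal Q(u)=|\nabla u|^2-|Du|^2$. Integrating the first identity in \eqref{divs} against $\rho$, for $\Psi$ and $\tP$ on $H$ and for $\tz$ on $\R^n$, we obtain
\begin{equation}\label{ident}
\begin{split}
\cE:=\int_H\rho q\,dV+\int_{\R^n\setminus H}\rho|\nabla\zeta|^2dx
={}&\int_H\rho|D\Psi|^2dV+\int_H\rho\big(\mathcal Q(\tP)-\mathcal Q(\tz)\big)dx\\
&-\int_H\rho'\,W_\Psi(\nabla t)\,dV+\int_H\rho'\,W_{\tP}(\partial_t)\,dx\\
&-\int_{\R^n}W_{\tz}(\nabla\rho)\,dx .
\end{split}
\end{equation}
The terms on $\partial H$ cancel, since $\Psi=\tP$ near it.

By the choice of $\beta$, the number $A=\int_H\rho r^{-2}dx$ is finite. Since $|d\phi|\le C/r$, we have $\int\rho|\nabla\tz|^2\le C(\cE+A)$. By \eqref{hardy} and the inequality $\|\Psi\|_t\le C\|\tP\|_t+Cw\|\nabla\Psi\|_t$,
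\begin{equation}\label{tail}
\int_{H\cap\{t\ge S\}}\rho\,t^{-2}\big(|\Psi|^2+|\tP|^2\big)dx\le CA+o(1)\cE .
\end{equation}
So \eqref{ident} gives $\cE\le CA+C\sqrt{A\cE}+o(1)\cE$, uniformly in $N$. For one large $S$ we conclude that $\cE\le CA$. Together with \eqref{hardy} this bounds $\Psi$ in $H^1_{\rm loc}$, and we let $N\to\infty$ along a subsequence.

From now on $\Psi$ denotes the limit. It is smooth and $D\Psi=0$. With $\zeta=\Psi-\one$ and $\tP=\one+\tz$, the quantities
\[
\cE(S)=\int_M\rho_S\,q\,dV\qquad\text{and}\qquad\int\rho_S\,r^{-2}|\tz|^2dx
\]
are finite for one, and hence for all, large $S$. Thus \eqref{hardy} holds, with $\int\rho|\nabla\tz|^2\le C\cE$, and so does \eqref{tail}. These bounds justify the integrations by parts at infinity, so \eqref{ident} holds with $\phi=1$. The first two terms on its right-hand side now vanish.

Since $\beta+2<n$, the same bounds show that the means of $|\Psi|^2$ over dyadic shells are bounded. Also $\Delta_g|\Psi|^2=2q\ge0$, and $\Delta_g$ is uniformly elliptic in divergence form. By the local maximum principle for subsolutions \cite[Theorem 8.17]{GT}, $\Psi$ is bounded. Hence so is $\tP$, and $|\theta^i|\le C$, $|\nabla\theta^i|\le C|\nabla\Psi|$.

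\emph{Step 3: the energy as a flux.} Put $E(t)=\int_{|x'|<4w}q\,dx'$. Call a quantity \emph{admissible} if its absolute value is at most
\[
o(1)\,\cE(S)+C\int_S^\infty|\rho''|\,w^{(n+1)/2}E^{1/2}dt .
\]
Our aim is to show that $\cE(S)$ is itself admissible. By \eqref{rho}, \eqref{hardy} and $w/t\to0$, the following are admissible:
\begin{equation}\label{adm}
\int|d\rho|\,|\tz|\,|\nabla\tz|\,dx,\qquad
\int|\rho'|\big(\|\tz\|_tE^{1/2}+wE\big)dt,\qquad
\int|\rho''|\,\|\tz\|_t^2dt .
\end{equation}
This takes care of the last term of \eqref{ident}.

Next we show that $\nabla t$ may be replaced by $\theta^n$ in \eqref{ident}. Let $\omega=\varphi^+(\theta^n-dt)$ for large $t$, where $\varphi^+$ is a cut-off in $|x'|/w$ which equals one on $H$ and is supported in $\{|x'|<3w\}$. Then $|\omega|\le C$ and $w\|d\omega\|_t\le C(wE^{1/2}+\|\tz\|_t)$. Lemma~\ref{Lpot} provides a function $\xi$, supported in $\{|x'|<4w\}$, with
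\begin{equation}\label{xi}
|\xi|\le Cw,\qquad\|\omega-d\xi\|_t\le C\big(wE^{1/2}+\|\tz\|_t\big).
\end{equation}
As $\dv W_\Psi=q$,
\[
\int\rho'\langle\omega,W_\Psi\rangle dV=\int\rho'\langle\omega-d\xi,W_\Psi\rangle dV-\int\xi\big(\rho'q+\rho''W_\Psi(\nabla t)\big)dV .
\]
Each term on the right is admissible, since $|W_\Psi|\le C|\nabla\Psi|$. So is the part of the left-hand side which comes from the complement of $H$, where $|\omega|\le C|\tz|$. This justifies the replacement.

Let $\Lambda=(|\Psi|^2-2)\theta^n$, and let $\tilde\Lambda$ be the same expression in $\tP$. By \eqref{divs},
\begin{align*}
\dv\Lambda&=\langle\theta^n,d|\Psi|^2\rangle=2\langle\theta^n,W_\Psi\rangle,\\
\dv\tilde\Lambda&=\partial_t|\tP|^2-2\langle D\tP,e_n\tP\rangle+O(|\tz||\nabla\tz|)=2W_{\tP}(\partial_t)+O(|\tz||\nabla\tz|).
\end{align*}
The $(n-1)$-form $*_g\Lambda-*_\delta\tilde\Lambda$ vanishes outside $H$. Let $F(t)$ be its integral over the slice at height $t$, oriented by $*dt$. By Stokes' theorem, \eqref{ident} now says that, up to admissible terms,
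\begin{equation}\label{flux}
\cE(S)=-\frac12\int\rho'F'dt=\frac12\int\rho''F\,dt .
\end{equation}
There is no term at infinity, because $|F|\le Cw^{n-1}$ and $\rho'w^{n-1}\to0$.

\emph{Step 4: the flux through one slice.} We claim that for large $t$
\begin{equation}\label{slice}
|F(t)|\le Cw^{(n+1)/2}E(t)^{1/2}+C\|\tz\|_t^2 .
\end{equation}
Fix $t$, and let $c_0>0$ be a small dimensional constant. If $|\bar\zeta(t)|\ge c_0$, then $|F|\le Cw^{n-1}\le C\|\tz\|_t^2$.

Otherwise, let $\bar\theta^i$ and $\bar\Lambda$ be the constant forms built from $\bar\Psi=\one+\bar\zeta(t)$. The $\bar\theta^i$ are close to the $dx^i$. So $*_\delta\bar\Lambda=\Pi(\bar\theta)$, where $\Pi$ is a linear combination of $(n-1)$-fold wedge products, with bounded constant coefficients.

Write $u\approx v$ if $u-v$ has $L^2$ norm at most $CwE^{1/2}$ on the disc $\{|x'|<2w\}$. The Poincar\'e inequality bounds $\Psi-\bar\Psi$ in this way on the annulus $\{w<|x'|<2w\}$. Hence $\tP\approx\bar\Psi$ and
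\[
*_\delta\tilde\Lambda\approx\Pi(\bar\theta).
\]
The tensor $Z=*_g\Lambda-\Pi(\theta)$ satisfies $|\nabla Z|\le C|\nabla\Psi|$ on the disc and $|Z|\le C|\Psi-\bar\Psi|$ on the annulus. So $Z\approx0$, by the Poincar\'e inequality again. With $\omega^i=\varphi(\theta^i-\bar\theta^i)$ we obtain
\[
*_g\Lambda\approx\Pi(\theta)\approx\Pi(\bar\theta+\omega).
\]
Now pull all forms back to the slice $\R^{n-1}$. The $\omega^i$ are bounded and compactly supported, and $\|d\omega^i\|_t\le CE^{1/2}$. The difference $\Pi(\bar\theta+\omega)-\Pi(\bar\theta)$ is a sum of terms $\omega^i\wedge\pi$, with $\pi$ bounded and $\|d\pi\|_t\le CE^{1/2}$. With $\xi^i$ given by Lemma~\ref{Lpot},
\[
\Big|\int\omega^i\wedge\pi\Big|=\Big|\int(\omega^i-d\xi^i)\wedge\pi-\int\xi^id\pi\Big|\le Cw^{(n+1)/2}E^{1/2}.
\]
The errors hidden in $\approx$ obey the same bound, by the Cauchy--Schwarz inequality. This proves \eqref{slice}.

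\emph{Step 5: the differential inequality.} By \eqref{adm}, \eqref{flux} and \eqref{slice}, $\cE(S)$ is admissible. For large $S$ we absorb the term $o(1)\cE(S)$ and use \eqref{rho}:
\[
\cE(S)^2\le C\int_S^\infty\rho\,t^{-4}w^{n+1}dt\cdot\int_S^\infty|t\rho'|E\,dt\le C\,\frac{w(S)^{n+1}}{S^3}\cdot S\cE'(S).
\]
Here we used $w(t)\le(t/S)^\gamma w(S)$ and $\beta>\gamma(n-1)-1>\gamma(n+1)-3$. Thus
\begin{equation}\label{ode}
\cE'(S)\ge c\,\frac{S^2}{w(S)^{n+1}}\,\cE(S)^2 .
\end{equation}
If $q\not\equiv0$, then $\cE>0$, and integrating $(-1/\cE)'$ from $T$ to $\infty$ gives
\begin{equation}\label{massbound}
I(T)<\infty\quad\text{and}\quad\cE(T)\le C/I(T)\qquad\text{for large }T .
\end{equation}

\emph{Proof of (a).} By \eqref{massbound} we have $q\equiv0$, and then $\tz=0$ by \eqref{hardy}. The $\theta^i$ are parallel and equal $dx^i$ outside $H$, so $g$ is flat. A complete flat manifold with Euclidean volume growth is $\R^n$.

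\emph{Proof of (b).} The metric is not flat, so \eqref{massbound} holds. Outside $H$ we have $1\le|\Psi|+|\tz|$. Apply the Poincar\'e inequality with $U'$ the slice of the sub-horn. For large $t$ it gives
\[
w^{n-1}\le C\big(\|\Psi\|^2_{L^2(U')}+w^2E+\|\tz\|_t^2\big)\le C\big(t^{2+\tau}E+\|\tz\|_t^2\big).
\]
Multiply by $t^{-2-\tau}$, integrate up to $T$, and use \eqref{hardy} with $S=T$. This yields $m_\tau(T)\le C+C\cE(T)$, and \eqref{massbound} concludes the proof.

\emph{Proof of (c).} Suppose there is such a sub-horn. Let $T\to\infty$ and $\varepsilon=w(T)/T\asymp T^{\alpha-1}$. Let $\mathcal M$ denote the mean over $\{T<t<2T,\ |x'|<4w(2T)\}$. Whether or not $q\equiv0$, we have $\cE(T)\le Cw(T)^{n+1}T^{-3}$. With \eqref{hardy} this gives $\mathcal M(w^2q)=O(\varepsilon^4)$ and $\mathcal M|\tz|^2=o(\varepsilon^2)$. By the Poincar\'e inequality and \eqref{xi},
\begin{equation}\label{means}
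\mathcal M\big||\Psi|^2-1\big|=o(\varepsilon),\qquad\mathcal M|\theta^n-dt-d\xi|=o(\varepsilon).
\end{equation}
We have $|\theta^n|_g\le|\Psi|^2$ and $g\to\delta$, while $\mathcal M(\partial_t\xi)=O(\varepsilon)$ because $|\xi|\le Cw$. Hence
\[
\mathcal M|\theta^n-dt|_\delta^2=\mathcal M\big(|\theta^n|^2_\delta-1\big)-2\mathcal M\big(\theta^n(\partial_t)-1\big)\le o(1).
\]
So $\mathcal M|d\xi|=o(1)$. As $\xi$ has compact support on each slice, $\mathcal M|\xi|=o(w(T))$.

The sub-horn contains a cylinder $\{T<t<(1+c_1)T,\ x'\in w(T)\Sigma''\}$, with $c_1\in(0,1)$ and a ball $\Sigma''$ independent of $T$. On it $\theta^n(\partial_t)\le|\Psi|^2(1-c_2\varepsilon)$, with $c_2>0$. Multiply $\partial_t\xi$ by a fixed non-negative bump function of $t/T$, supported in $(1,1+c_1)$, and average over the cylinder. By \eqref{means} the result is at most $-c_3\varepsilon+o(\varepsilon)$, with $c_3>0$. An integration by parts shows that it is $O(\mathcal M|\xi|/T)=o(\varepsilon)$. This is a contradiction.
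\end{proof}

\section{Weighted inequalities}\label{Sineq}

We shall use Bogovski\u\i's operator in the following form. If $U\subset\R^n$ is a bounded connected Lipschitz domain, there is a pseudodifferential operator $B_U$ of order $-1$ such that $\dv B_Uf=f$ and $\supp B_Uf\subset\overline U$ whenever $f\in L^2$ is supported in $\overline U$ and $\int f=0$. For $U$ star-shaped with respect to a ball this is proved in \cite[Section 3]{CM}. The general case follows as usual: one covers $U$ by finitely many such domains, splits $f$ by a partition of unity, and corrects the integrals of the pieces by fixed bump functions in the overlaps.

\begin{proposition}\label{Pdiv}
Let $(\Omega,\chi)$ be a gluing region and $J\ge0$. There is a linear map which takes $f\in H^k_{\rm loc}(\R^n)$ supported in $\overline{\Omega_J}$ to a symmetric tensor $\kappa$ supported in $\overline{\Omega_J}$, with
\[
\partial_i\partial_l\kappa^{il}=f,\qquad\|\kappa\|_{k+2,j}\le C\max_{i\ge J,\ |i-j|\le4}[f]_i ,
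\]
where $C$ is independent of $J$ and $j$. On each bounded set, $\kappa$ is obtained from the values of $f$ on a larger bounded set by a pseudodifferential operator of order $-2$. Up to terms of lower order its symbol is bounded by $C|\xi|^{-2}$, with $C$ independent of the set.
\end{proposition}

\begin{proof}
The equation $\dv v=f$ is invariant under diffeomorphisms when $v$ and $f$ are treated as densities. So we can transport $B_{U_1}$ to operators $B_j$ on $U_j$, $j\ge1$. We take $B_0=B_{U_0}$. Then $\|B_jf\|_{l+1,j}\le C_lw_j\|f\|_{l,j}$, uniformly in $j$.

Choose $\vartheta_j\in C_c^\infty(U_j\cap U_{j+1})$ with $\int\vartheta_j=1$ and $|\partial^l\vartheta_j|\le C_lw_j^{-n-l}$. Put $M_j(f)=\int\Phi_jf$, with the convention $\Phi_{J-1}=0$, and
\[
Bf=\sum_{j\ge J}B_j\big((\Phi_j-\Phi_{j-1})f+M_{j-1}(f)\vartheta_{j-1}-M_j(f)\vartheta_j\big).
\]
The argument of $B_j$ is supported in $\overline{U_j}$ and has zero integral, and these arguments add up to $f$. Hence $\dv Bf=f$ and
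\begin{equation}\label{Best}
\|Bf\|_{l+1,j}\le C_l\max_{i\ge J,\ |i-j|\le2}\big(w_i\|f\|_{l,i}+w_i^{1-n}|M_i(f)|\big).
\end{equation}
Apply $B$ to each component of $Bf$, and let $\kappa$ be the symmetric part of the result. Testing $\dv Bf=f$ against $\Phi_j\,(x-x_{(j)})$ gives
\[
M_j(Bf)=-\int\Phi_j\,(x-x_{(j)})f-\int(x-x_{(j)})\,d\Phi_j(Bf).
\]
The last term is at most $Cw_j^n\|Bf\|_{0,j}$ in norm. Using \eqref{Best} twice now gives the estimate. The last assertion holds because the sum is locally finite, the terms containing $M_j$ are smoothing, and the rescaled operators $w_j^{-1}B_j$ have uniformly bounded symbols.
\end{proof}

The next lemma is where condition \eqref{cond} enters.

\begin{lemma}\label{Lm}
Under \eqref{cond} we have $a\le C\,mI\,(w/t)^2$ and $\int_1^Ta^2w^{n-3}dt\le Cm(T)$.
\end{lemma}

\begin{proof}
The first bound follows from $I(t)\ge\int_t^{2t}u^2w(u)^{-n-1}du\ge c\,t^3w^{-n-1}$. For the second, note that $a^2w^{n-3}=-m^2I'$. If the interval $\{2^i\le m<2^{i+1}\}$ is non-empty, with left endpoint $T_i$, it contributes at most $4^{i+1}I(T_i)\le C2^i$. Now sum over $2^i\le m(T)$.
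\end{proof}

We turn to the two inequalities needed in Section~\ref{Srigid}, whose notation we keep. The first improves Hardy's inequality when the source is confined to the horn.

\begin{proposition}\label{Phardy}
There are $\nu,C>0$, independent of $S$, with the following property. If $u$ is a smooth $\mathrm{End}(\mathbb S_0)$-valued function on $\R^n$, with $u/r,\nabla u\in L^2(\rho\,dx)$ and $Du=0$ outside $H$, then
\[
\int\rho\,r^{\nu-2}|u|^2dx\le C\int\rho\,|Du|^2dx .
\]
\end{proposition}

\begin{proof}
Let $A_0=\{|x|<2\}$ and $A_j=\{2^j\le|x|<2^{j+1}\}$ for $j\ge1$. Let $f_j$ be the restriction of $Du$ to $A_j$, and let $G$ be the fundamental solution of $D$, so that $|G|\le C|x|^{1-n}$. Put
\[
v_j=2^{-jn}|H\cap A_j|\le C2^{-j(1-\gamma)(n-1)} .
\]
Then $2^{-i}\|G*f_j\|_{L^2(A_i)}\le Cc_{ij}\|f_j\|_{L^2}$, with
\[
c_{ij}=\begin{cases}
2^{-(i-j)n/2}\,v_j^{1/2},&j<i-1,\\
v_j^{1/(2n)},&|i-j|\le1,\\
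2^{-(j-i)(n-2)/2}\,v_j^{1/2},&j>i+1.
\end{cases}
\]
The first and third cases follow from the pointwise bound on $G$ and the Cauchy--Schwarz inequality. The second follows from Young's inequality, with $G\in L^{2n/(2n-1)}_{\rm loc}$ and $f_j\in L^{2n/(n+1)}$, and from H\"older's inequality.

On $A_i$ we have $\rho\asymp\varrho_i:=\min\{1,(2^i/S)^{-\beta}\}$. Since $\beta<n-2$, for small $\nu>0$ we get
\[
2^{\nu i/2}(\varrho_i/\varrho_j)^{1/2}c_{ij}\le C2^{-\nu|i-j|}.
\]
Schur's test gives the inequality with $G*Du$ in place of $u$ on the left. The difference $u-G*Du$ is harmonic and lies in $L^2(r^{-\beta-2}dx)$. As $\beta+2<n$, it vanishes by the mean-value property.
\end{proof}

\begin{lemma}\label{Lpot}
Let $\omega$ be a smooth one-form on $\{t>t_*\}$, with $t_*\ge1$, supported in $\{|x'|<3w\}$. There is a smooth function $\xi$, supported in $\{|x'|<4w\}$, with
\[
|\xi|\le Cw\sup|\omega|,\qquad\|\omega-d\xi\|_t\le Cw\|d\omega\|_t .
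\]
The same holds for one-forms on a single slice $\R^{n-1}$.
\end{lemma}

\begin{proof}
Let $\xi_0=\int_{-\infty}^{x^1}\omega_1\,dx^1$. For every index $i$,
\[
\partial_i\xi_0-\omega_i=\int_{-\infty}^{x^1}(\partial_i\omega_1-\partial_1\omega_i)\,dx^1 ,
\]
so $\|d\xi_0-\omega\|_t\le Cw\|d\omega\|_t$. On the annulus $\{3w<|x'|<4w\}$ we have $\omega=0$, and $\xi_0=0$ on its half $\{x^1<0\}$. By the Poincar\'e inequality, the $L^2$ norm of $\xi_0$ on the annulus is at most $Cw^2\|d\omega\|_t$. It remains to multiply $\xi_0$ by a cut-off in $|x'|/w$ which passes from one to zero within the annulus.
\end{proof}

\section{Applications}\label{Sappl}

We first combine Theorems~\ref{Tglue} and~\ref{Trigid} for a general profile.

\begin{theorem}\label{Tiff}
Let $(\Omega,\chi)$ be a horn-like gluing region with a sub-conical profile, and let $0<\tau\le n-2$. If $\sup m_\tau I<\infty$, then any two AE metrics of order $\tau$ can be glued across $\lambda\Omega$ for all large $\lambda$. Otherwise there are two such metrics which cannot be glued for any $\lambda$.
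\end{theorem}

\begin{proof}
Let $\psi$ be a cut-off which vanishes near the origin and equals one outside a small closed ball disjoint from $\overline\Omega$. Gluing across $\lambda\Omega$ amounts to gluing across $\Omega$ the metrics
\begin{equation}\label{scale}
g_\lambda=\delta+\psi\,\big(g_{il}(\lambda x)-\delta_{il}\big)dx^idx^l
\end{equation}
and $\hat g_\lambda$, defined likewise. They satisfy $|\partial^l(g_\lambda-\delta)|\le C_l\lambda^{-\tau}r^{-\tau-l}$. Take $g_0=\delta$ and $m=m_\tau$. Then $m\ge c\,t^{-1-\tau}w^{n-1}$, so $m$ is doubling and $t^{-\tau}\le Ca$. Hence $\|g_\lambda-\delta\|$ and $\eta$ are $O(\lambda^{-\tau})$, and Theorem~\ref{Tglue} applies for large $\lambda$. The glued metric tends to $\delta$, because $a\le C(w/t)^2\to0$.

Conversely, take $g=\delta$ and $\hat g=(1+r^{-\tau})^{4/(n-2)}\delta$. Since
\[
\Delta r^{-\tau}=-\tau r^{-\tau-4}\big(n+(n-2-\tau)|x|^2\big),
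\]
we have $R(\hat g)>0$, and $R(\hat g)\ge c\,r^{-2-\tau}$ if $\tau<n-2$. A gluing of this pair, scaled back by $\lambda$, satisfies the hypotheses of Theorem~\ref{Trigid}. For $\tau<n-2$, part (b) gives $\sup m_\tau I<\infty$. For $\tau=n-2$ the function $m_\tau$ is bounded, and part (a) gives $I(1)<\infty$.
\end{proof}

For $\tau=n-2$ the criterion is simply $\int^\infty t^2w^{-n-1}dt<\infty$. For example, a width $w\asymp t^{3/(n+1)}(\log t)^\sigma$ allows the gluing exactly when $\sigma>1/(n+1)$.

\begin{proof}[Proof of Theorem~\ref{Tintro}]
(1) For $w=t^\alpha$, the integral $I$ is finite exactly when $\alpha>3/(n+1)$, and then $I\asymp T^{3-\alpha(n+1)}$. If $\alpha(n-1)>1+\tau$, then $m_\tau I\asymp T^{2-2\alpha-\tau}$. Otherwise $m_\tau$ grows at most logarithmically, $m_\tau I$ is bounded, and $\tau\ge\alpha(n-1)-1>2-2\alpha$. So (1) follows from Theorem~\ref{Tiff}.

(2) \emph{Necessity.} Let $g=\delta$. If $\alpha\le3/(n+1)$, let $\hat g$ be one of Corvino's scalar-flat metrics on $\R^n$ which are Schwarzschild, with positive mass, near infinity \cite{Cor}. A gluing would contradict Theorem~\ref{Trigid}(a). If $3/(n+1)<\alpha\le1-\tau$, let $\hat g$ be the pull-back of $\delta$ by the diffeomorphism $x\mapsto x-\frac12r^\alpha e_n$. It is flat and AE of order $1-\alpha\ge\tau$, and $\hat g_{nn}\le1-c\,t^{\alpha-1}$ far out in the horn. A gluing would contradict Theorem~\ref{Trigid}(c).

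\emph{Sufficiency.} We may assume that $1-\alpha<\tau<1$. We first improve the coordinates near the axis. Write $g_\lambda=\delta+p$ as in \eqref{scale}. In the next two displays $i,j,l<n$, the tensor $p$ and its derivatives are evaluated at $(0,t)$, and a prime denotes $d/dt$. Let
\begin{align*}
V_i&=A_i+\big(\tfrac12p_{ij}+\Gamma_{ij}\big)x^j+\tfrac14\big(\partial_jp_{il}+\partial_lp_{ij}-\partial_ip_{jl}\big)x^jx^l,\\
V_n&=A_n+(p_{ni}-A_i')x^i+\tfrac14\big(\partial_ip_{nj}+\partial_jp_{ni}-p_{ij}'\big)x^ix^j,
\end{align*}
where $A$ and the antisymmetric matrix $\Gamma$ solve
\[
A_n'=\tfrac12p_{nn},\qquad A_i''=p_{ni}'-\tfrac12\partial_ip_{nn},\qquad\Gamma_{ij}'=\tfrac12(\partial_jp_{ni}-\partial_ip_{nj}),
\]
with $A(1)=0$ and $A_i',\Gamma_{ij}\to0$ at infinity. A direct computation shows that $p-\mathcal L_V\delta$ and its first derivatives vanish on the axis.

Cut $V$ off, by a symbol of order zero, outside a truncated cone containing $\Omega^+\cap\{t\ge2\}$. Then $|\partial^lV|\le C_l\lambda^{-\tau}r^{1-\tau-l}$ on $\R^n$. For large $\lambda$ the map $\phi=\mathrm{id}-V$ is a diffeomorphism, and Taylor's formula gives, on $\Omega^+$,
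\[
w^l|\partial^l(\phi^*g_\lambda-\delta)|\le C_l\lambda^{-\tau}\big(t^{-\tau}(w/t)^2+t^{-2\tau}\big)\le C_l\lambda^{-\tau}t^{2\alpha-2-\sigma},
\]
where $\sigma=\min\{\tau,\ 2(\tau+\alpha-1),\ \alpha(n+1)-3\}>0$. Define $\hat V$ and $\hat\phi$ from $\hat g_\lambda$ in the same way.

Choose a slightly smaller gluing region $(\Omega',\chi)$, whose points lie at distance at least $cw$ from $\partial\Omega$. Take $g_0=\delta$ and $m=t^{\alpha(n+1)-3-\sigma}$, so that \eqref{cond} holds and $a=t^{2\alpha-2-\sigma}$. The scalar curvatures of $\phi^*g_\lambda$ and $\hat\phi^*\hat g_\lambda$ are $O(\lambda^{-\tau})$, are supported in a fixed bounded set, and vanish on $\Omega'$. For large $\lambda$, Theorem~\ref{Tglue} gives a gluing $G$ of these two metrics across $\Omega'$.

Finally let $\Theta=\mathrm{id}-\chi\hat V-(1-\chi)V$. We have $|d\Theta-\mathrm{Id}|\le C\lambda^{-\tau}r^{1-\tau-\alpha}$, and $\Theta$ moves the points of $\Omega$ by at most $C\lambda^{-\tau}w$. For large $\lambda$ it is therefore a diffeomorphism with $\Theta(\overline{\Omega'})\subset\Omega$. The metric $(\Theta^{-1})^*G$ tends to $\delta$, is scalar-flat on $\Omega$, and equals $\hat g_\lambda$ and $g_\lambda$ on the two sides of $\Omega$. It is the required gluing.
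\end{proof}

\begin{thebibliography}{99}
\bibitem{ACR} S.~Aretakis, S.~Czimek and I.~Rodnianski, \emph{The characteristic gluing problem for the Einstein equations and applications}, arXiv:2107.02441.
\bibitem{BF} H.~Bray and F.~Finster, \emph{Curvature estimates and the positive mass theorem}, Comm. Anal. Geom. \textbf{10} (2002), 291--306.
\bibitem{Car} A.~Carlotto, \emph{The general relativistic constraint equations}, Living Rev. Relativ. \textbf{24} (2021), no.~2.
\bibitem{CS} A.~Carlotto and R.~Schoen, \emph{Localizing solutions of the Einstein constraint equations}, Invent. Math. \textbf{205} (2016), 559--615.
\bibitem{CD} P.~T.~Chru\'sciel and E.~Delay, \emph{On Carlotto-Schoen-type scalar-curvature gluings}, arXiv:1611.00893.
\bibitem{Cor} J.~Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.
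\bibitem{CM} M.~Costabel and A.~McIntosh, \emph{On Bogovski\u\i\ and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. \textbf{265} (2010), 297--320.
\bibitem{Delay} E.~Delay, \emph{Localized gluing of Riemannian metrics in interpolating their scalar curvature}, Differential Geom. Appl. \textbf{29} (2011), 433--439.
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{IMOT} P.~Isett, Y.~Mao, S.-J.~Oh and Z.~Tao, \emph{Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I: General theory}, arXiv:2509.04617.
\bibitem{LL} B.~Le Floch and P.~G.~LeFloch, \emph{Optimal localization for the Einstein constraints}, arXiv:2312.17706; see also arXiv:2607.28599 and arXiv:2610.39262.
\bibitem{MOT} Y.~Mao, S.-J.~Oh and Z.~Tao, \emph{Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties}, arXiv:2308.13031.
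\bibitem{MT} Y.~Mao and Z.~Tao, \emph{Localized initial data for Einstein equations}, arXiv:2210.09437.
\bibitem{Witten} E.~Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.
\end{thebibliography}

\end{document}
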